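\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Simple zeros of quadratic $L$-functions over a fixed function field}
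\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an odd prime power $q$. We show that for one hundred percent of the monic squarefree polynomials $D\in\F_q[t]$ of odd degree, every zero of $L(s,\chi_D)$ is simple. Equivalently, the Jacobian of $y^2=D(t)$ almost always has a commutative ring of $\F_q$-endomorphisms. The proof is $2$-adic. We use the Legendre symbols between the prime factors of $D$ to bound the degree of a repeated Frobenius eigenvalue, and higher symbols to exclude the remaining candidates.
\end{abstract}

\maketitle

\section{Introduction}

The simplicity conjecture predicts that the nontrivial zeros of a Dirichlet $L$-function are all simple. Over a function field these zeros correspond to eigenvalues of Frobenius, so the analogous question asks whether the Frobenius of a curve has a repeated eigenvalue.

Let $q$ be an odd prime power, let $N=2g+1$, and let $\mathcal{H}_N$ be the set of monic squarefree $D\in\F_q[t]$ of degree $N$. Let $J_D$ be the Jacobian of $y^2=D(t)$, and let $F_D(x)=\prod_{j=1}^{2g}(x-a_j)$ be its characteristic polynomial of Frobenius. Then
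\[
L(s,\chi_D)=\prod_{j=1}^{2g}(1-a_jq^{-s}),\qquad |a_j|=\sqrt q,
\]
and the zeros are all simple exactly when $F_D$ is squarefree. This can fail. For instance Li \cite{Li} found infinitely many quadratic characters whose $L$-function vanishes at $s=1/2$, and such a zero has even order. The expected statement, in line with the philosophy of Katz and Sarnak \cite{KS}, is the following.

\begin{conjecture}\label{conj}
For fixed $q$, the proportion of $D\in\mathcal{H}_{2g+1}$ for which $L(s,\chi_D)$ has a multiple zero tends to $0$ as $g\to\infty$.
\end{conjecture}

When $g$ is fixed and $q$ grows, Chavdarov \cite{Chav} showed that $F_D$ is usually irreducible. Kowalski \cite{Kow} extended this to $g$ growing slowly with $q$. For fixed $q$, Bui and Florea \cite{BF} used pair correlation to show that on average more than $67\%$ of the zeros are simple. There are also results at a single point. Ellenberg, Li and Shusterman \cite{ELS} bounded the probability of vanishing at a given point by a quantity which tends to $0$ with $1/q$. Koymans, Pagano and Shusterman have announced nonvanishing at $s=1/2$ with probability one when $q\equiv3\bmod4$. Conjecture \ref{conj} concerns all $2g$ zeros at once, and their positions are not known in advance.

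Our main result is that the conjecture holds for every odd $q$.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that for every odd prime power $q$ and every $g\ge2$
\[
\frac{|\{D\in\mathcal{H}_{2g+1}: L(s,\chi_D)\text{ has a multiple zero}\}|}{|\mathcal{H}_{2g+1}|}\ll_q(\log g)^{-\delta}.
\]
\end{thm}

\begin{cor}\label{cor:main}
For all but a proportion $O_q((\log g)^{-\delta})$ of $D\in\mathcal{H}_{2g+1}$, the ring $\mathrm{End}_{\F_q}(J_D)$ is commutative and $L(1/2,\chi_D)\neq0$.
\end{cor}

We first express the multiplicity of a root $a$ of $F_D$ as the corank of a $2$-adic matrix $M(a)$, which has one row for each prime factor of $D$. To first order its entries are Legendre symbols over constant field extensions. We compute the average size of the kernel using the unlinked indices of Heath-Brown \cite{HB} and Fouvry and Kl\"uners \cite{FK}. We then follow the corank one prime at a time, in the manner of Swinnerton-Dyer \cite{SD}. This shows that a multiple root almost always has degree less than $\log g$ over $\Q$. Its conjugates have absolute value $\sqrt q$, so it belongs to a short list which does not depend on $D$.

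Each number on the list is then excluded by examining about $(\log g)^{0.95}$ further $2$-adic digits of $M(a)$. The idea of controlling the $k$th digit by varying about $k$ primes is due to Smith \cite{Smith1,Smith2}. We prove the version we need directly, using Fox derivatives.

\section{Counting multiple zeros}

Let $\ord$ be the valuation on $\overline{\Q}_2$ with $\ord2=1$. Let $\OO$ be its valuation ring, $\fm$ the maximal ideal, and $\fa=\{z:\ord z\ge1/3\}$. A vector over $\OO$ is \emph{primitive} if some coordinate is a unit. We identify the roots of unity of odd order in $\OO$ with $\Fb_2^{\times}$. Implied constants may depend on $q$.

\subsection{The matrix $M$}
Let $\Omega$ be the maximal pro-$2$ extension of $\Fb_q(t)$, and put $G=\Gal(\Omega/\F_q(t))$ and $\overline G=\Gal(\Omega/\Fb_q(t))$. Embed $\Omega$ in $\bigcup_m\Fb_q((t^{-1/2^m}))$, and let $\varphi\in G$ raise coefficients to the $q$th power. If $f\in\F_{q^h}[t]$ is monic, then $\varphi^h$ fixes $\sqrt f$.

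A \emph{marking} of a monic prime $P$ of degree $d$ consists of a place of $\Omega$ above $P$, a generator $\tau_P$ of its inertia group, and a Frobenius element $\sigma_P$ in its decomposition group. The place lies above a root $\alpha_P$ of $P$, and $\sigma_P\tau_P\sigma_P^{-1}=\tau_P^{q^d}$. Define
\[
y_P=\sigma_P\varphi^{-d}\in\overline G,\qquad \tau_{P,k}=\varphi^k\tau_P\varphi^{-k}\quad(0\le k<d).
\]
Thus $\tau_{P,k}$ generates an inertia group above $\alpha_P^{q^k}$.

For a finite set $S$ of marked primes, let $\overline G_S$ be the largest quotient of $\overline G$ unramified outside $S$ and $\infty$. It is a free pro-$2$ group \cite[Exp.~XIII]{SGA}. The $\tau_{P,k}$ with $P\in S$ form a basis, since they do so modulo the Frattini subgroup. So we have Fox derivatives $\partial/\partial\tau_{P,k}$ with values in $\Z_2[[\overline G_S]]$ (see \cite{Ihara}), and these are compatible with shrinking $S$. We extend locally constant functions on $\overline G_S$ linearly to the completed group ring.

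Let $D=P_1\cdots P_n$ with each $P_i$ marked, and write $d_i$, $y_i$, $\tau_{i,k}$ accordingly. Define $\eta_j:\overline G\to\{0,1\}$ by $\gamma\sqrt{P_j}=(-1)^{\eta_j(\gamma)}\sqrt{P_j}$, and put $\chi=\prod_j(1-2\eta_j)$. For $T\subset\{1,\dots,n\}$ let $\eta_T=\prod_{j\in T}\eta_j$ and
\[
b_{ij}^T(x)=\sum_{0\le k<d_j}\eta_T\left(\frac{\partial y_i}{\partial\tau_{j,k}}\right)x^k\in\Z_2[x].
\]
This polynomial depends only on the marked primes with indices in $T\cup\{i,j\}$. Define $n\times n$ matrices $B$ and $M$ by
\begin{equation}\label{eq:B}
\begin{aligned}
B_{ij}(x)&=\sum_T(-2)^{|T|}b_{ij}^T(x)+\delta_{ij}\frac{\chi(y_i)-1}{2}x^{d_i},\\
M(x)&=\diag(x^{d_i}-1)+2B(x).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:M}
For $a\ne1$, the multiplicity of $a$ as a root of $F_D$ is $\dim\ker M(a)$. Moreover $M(1)\mathbf 1=0$, where $\mathbf 1=(1,\dots,1)$.
\end{prop}

\begin{proof}
Let $S=\{P_1,\dots,P_n\}$, and let $Z^1$ be the space of continuous cocycles $\overline G_S\to\overline\Q_2(\chi)$. Since $N$ is odd, the curve $y^2=D(t)$ is ramified over every puncture. Hence $Z^1$ modulo the coboundary $(1-\chi)/2$ is $\mathrm{Hom}(T_2J_D,\overline\Q_2)$. Conjugation by $\varphi$ fixes this coboundary. It acts on the quotient with characteristic polynomial $F_D$, and the action is semisimple \cite{Tate}. So the multiplicity of $a$ is the dimension of the $a$-eigenspace in $Z^1$.

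A cocycle $c$ may take arbitrary values on the basis, and $c(\gamma)=\sum\chi(\partial\gamma/\partial\tau_{j,k})c(\tau_{j,k})$. It lies in the $a$-eigenspace exactly when, for some vector $u$, we have $c(\tau_{i,k})=a^ku_i$ and
\[
a^{d_i}u_i=c(\varphi^{d_i}\tau_{i,0}\varphi^{-d_i})=c\big(y_i^{-1}\tau_{i,0}^{q^{d_i}}y_i\big)=\chi(y_i)(u_i-2c(y_i)).
\]
These equations say $M(a)u=0$. The coboundary is the solution with $a=1$ and $u=\mathbf 1$.
\end{proof}

\subsection{Legendre symbols}
Let $h=2^ve$ with $e$ odd, and put
\[
I_h=\{i:h\mid d_i\},\qquad A_h=\F_2[x]/(x^h-1),\qquad \kappa=(q^h-1)/2\bmod2 .
\]
For $i\in I_h$ let $\epsilon_i=d_i/h\bmod 2$. We call $i$ \emph{odd} if $\epsilon_i=1$ and \emph{even} otherwise. Let $P_i^{(k)}$ be the minimal polynomial of $\alpha_{P_i}^{q^k}$ over $\F_{q^h}$. We write $[\,\cdot/\cdot\,]\in\F_2$ for additive Legendre symbols.

\begin{lem}\label{lem:symbols}
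For distinct $i,j\in I_h$, the following hold in $A_h$:
\begin{gather*}
B_{ij}(x)=\sum_{k\bmod h}[P_j^{(k)}/P_i^{(0)}]x^k,\qquad
B_{ji}(x)=B_{ij}(x^{-1})+\kappa\epsilon_i\epsilon_j\sum_{k\bmod h}x^k,\\
B_{ii}(x)=\beta_i(x)+\sum_{1\le i'\le n,\ i'\ne i}[P_{i'}/P_i].
\end{gather*}
Here $\beta_i$ depends only on the marked prime $P_i$. If $\zeta\in\Fb_2$ has order $e$ and $\omega=\sum_{0<k<e/2}\zeta^k$, then
\begin{equation}\label{eq:spin}
\beta_i(\zeta)=c_i+p_i(\zeta)+p_i(\zeta^{-1})+\kappa\epsilon_i\omega
\end{equation}
for some $c_i\in\F_2$ and $p_i\in\F_2[x]$.
\end{lem}

\begin{proof}
Modulo $2$ only $T=\emptyset$ contributes to \eqref{eq:B}. In $A_h$, the coefficient of $x^k$ in $b_{ij}^{\emptyset}$ records the action of $y_i$ on $\sqrt{P_j^{(k)}}$. This is the action of $\sigma_{P_i}$, because $\varphi^{d_i}$ fixes that square root. The same holds for $j=i$ and $k\not\equiv0$. This gives the first formula, and also the third, with $\beta_i=b_{ii}^\emptyset+\eta_i(y_i)$.

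Quadratic reciprocity and Galois conjugation give $[P_j^{(k)}/P_i^{(0)}]=[P_i^{(-k)}/P_j^{(0)}]+\kappa\epsilon_i\epsilon_j$. This proves the second formula. With $j=i$ it proves \eqref{eq:spin}, since $\kappa=0$ when $v\ge1$.
\end{proof}

Note that $B_{ji}(\zeta)=B_{ij}(\zeta^{-1})$ for $i\ne j$, unless $h=1$ and both indices are odd.

\subsection{Types and pencils}
A root $a$ of $F_D$ is a unit of $\OO$, so $\rho=\ord(a-\zeta)>0$ for a unique root of unity $\zeta$ of odd order $e$. Put $v=0$ if $\rho>2/3$. Otherwise define $v\ge1$ by $2/3<2^v\rho\le4/3$. We say that $a$ has \emph{type} $(\zeta,v)$, and we always write $h=2^ve$. Then $\ord(a^h-1)=2^v\rho$.

Let $r=|I_h|$ and $E=\diag(\epsilon_i)$. The \emph{pencil} of a matrix $C$ indexed by $I_h$ is the matrix in homogeneous variables $(\mu,\lambda)$ whose odd rows are those of $\mu C+\lambda E$ and whose even rows are those of $C$. At the finite point $(1,\lambda)$ it is $C+\lambda E$. At $\infty=(0,1)$ its corank is that of the block of $C$ on the even indices.

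Let $\PP$ be the pencil of $(B_{ij}(\zeta))_{i,j\in I_h}$ over $\F_2(\zeta)$. For $\pi\in\mathbb{P}^1(\Fb_2)$, let $\nu(\pi)$ be the least order of vanishing at $\pi$ of a minor of $\PP$ of size $r-1$. Thus $\nu(\pi)>0$ exactly when the corank at $\pi$ is at least $2$.

\begin{lem}\label{lem:normalize}
Let $a$ have type $(\zeta,v)$ and put $\lambda_a=(a^h-1)/2$. Divide row $i$ of $M(a)$ by $a^{d_i}-1$ if $i\notin I_h$, and by $2$ if $i\in I_h$. If $\lambda_a\notin\OO$, divide the odd rows further by $\lambda_a$. The resulting matrix is integral. Modulo $\fa$, its rows outside $I_h$ are those of the identity, and its block on $I_h$ is the pencil of $B(a)$ at $(1,\lambda_a)$ or $(\lambda_a^{-1},1)$ respectively. The same holds for the transposes.
\end{lem}

\begin{proof}
If $i\notin I_h$ then $\ord(a^{d_i}-1)\le2/3$. If $i\in I_h$ then
\[
(a^{d_i}-1)/2=\lambda_a(1+a^h+\dots+a^{d_i-h}).
\]
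This differs from $\epsilon_i\lambda_a$ by an element of $2\lambda_a\OO+(a^h-1)\lambda_a\OO\subset\fa$.
\end{proof}

In particular a multiple root requires $r\ge2$. Also, an integral vector in the left or right kernel of $M(a)$ has all its coordinates outside $I_h$ in $\fa$.

\begin{lem}\label{lem:count}
The number of distinct multiple roots of type $(\zeta,v)$ is at most $3\cdot2^v\sum_\pi\nu(\pi)$.
\end{lem}

\begin{proof}
Write $x=\zeta(1+\varpi y)$ with $\varpi^{2^v}=2$, and normalize the rows of $M(x)$ as in Lemma \ref{lem:normalize}. Every minor of size $n-1$ vanishes at the multiple roots. On the circle $\ord y=0$ the function $(x^h-1)/2$ reduces to $y^{2^v}$. So for each $\pi$ there is a minor $f$ whose reduction vanishes to order $m=2^v\nu(\pi)$ at the unique point above $\pi$. For $\pi=\infty$ we use the normalization in which the odd rows are divided by $x^h-1$. If $\pi\ne0,\infty$, or if $\pi=0$ and $v=0$, the corresponding roots lie in an open disc in which $f$ has $m$ zeros.

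Suppose $\pi=0$ and $v\ge1$. The roots in question satisfy $0<\ord y\le2^{-v}/3$. On the larger annulus $0\le\ord y\le2^{-v}/2$, the function $f=\sum f_ky^k$ is analytic and bounded by $1$. Hence $V(z)=\min_k(\ord f_k+kz)$ is concave and nonnegative on $[0,2^{-v}/2]$, with $V(0)=0$ and initial slope $m$. Its slope just after $2^{-v}/3$ is therefore at least $-2m$. The drop in slope counts the zeros of $f$, so there are at most $3m$. For $\pi=\infty$ the same argument applies with $y^{-1}$ in place of $y$.
\end{proof}

\section{Equidistribution of the symbols}

From now on $N$ is large, and
\[
\ell=\log N,\qquad s=\lfloor\log^2\ell\rfloor,\qquad K=\lfloor\ell^{0.95}\rfloor .
\]
An event holds \emph{almost always} if it fails with probability $O(\ell^{-\delta})$ for an absolute $\delta>0$. A probability is \emph{negligible} if it is $O_C(\ell^{-C})$ for every $C$.

An index $i$ is \emph{small} if $d_i\le\ell^{10}$ and \emph{large} otherwise. It is \emph{very large} if $d_i\ge\exp(\ell^{0.97})$. Let $f(e)$ be the order of $2$ modulo $e$, and call an odd number $e$ \emph{special} if $f(e)\le100\log\ell$. The divisor bound, applied to the numbers $2^f-1$, shows that there are $\ell^{o(1)}$ special numbers.

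\begin{lem}\label{lem:anatomy}
A uniformly random $D\in\mathcal H_N$ almost always has the following properties.
\begin{enumerate}
\item We have $|I_h|\le4\ell/h+s$ for all $h$, and $|I_h|\le1$ for $h>\ell^3$.
\item For $h\le\ell^{0.99}$, each class modulo $2h$ contains $d_i$ for at least $\ell/(5h)$ very large $i$.
\item There are at most $s$ small indices, and the large indices have distinct degrees.
\item If $h>\ell^{0.001}$ then $I_h$ has at most one small index. If $2^v>\ell^{0.1}$ then $I_{2^v}$ has none.
\item Let $h=2^ve$ with $e$ special. If $h>\ell^{0.99}$ then every index in $I_h$ is very large. If $h>\ell^{1.01}$ then $I_h$ is empty.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|\mathcal H_N|\ge q^N/2$, the expected number of ordered tuples of distinct prime factors of given degrees $m_1,\dots,m_k$ is at most $2/(m_1\cdots m_k)$. Thus $\Prob(|I_h|\ge k)\le2((\ell+1)/h)^k/k!$, which gives (1). The same first moment bound gives (3), (4) and (5).

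For a random monic polynomial of degree $N$, the numbers of prime factors of each degree $d\le\sqrt N$ are within $O(N^{-1/2})$, in total variation, of independent negative binomial variables \cite{ABT}. These are nonzero with probability $(1+o(1))/d$ as $d\to\infty$. The sum of $1/d$ over a class modulo $2h$ in $[\exp(\ell^{0.97}),\sqrt N]$ is $(1+o(1))\ell/(4h)$. Chernoff's inequality now gives (2).
\end{proof}

By (1) and (2), for every $h>1$ there are at least $K$ very large indices outside $I_h$.

We condition on degrees satisfying the lemma and on the small primes, which we mark arbitrarily. The large primes are then independent and uniform among the primes of their degrees. We mark each by conjugating a fixed marking by an independent Haar random element of $G$. All estimates below are uniform in the conditioning. Only types with $h\le\ell^3$ matter, and there are at most $\ell^6$ of these.

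We will use the Riemann hypothesis for curves \cite{Weil} in the following form. Let $\theta$ be the character of a tame Artin representation of $\F_q(t)$ which has no geometric invariants and is ramified at $O(N)$ geometric points. Then
\begin{equation}\label{eq:weil}
\Ex_{\deg P=d}\,\theta(\sigma_P)\ll\theta(1)Nq^{-d/2}.
\end{equation}
The constant does not depend on $q$, so we may also apply this over $\F_{q^h}$.

Given $h\le\ell^3$, choose a very large index $i_0$, with $i_0\notin I_h$ if $h>1$ and with $d_{i_0}$ odd if $h=1$. Put $I=I_h\setminus\{i_0\}$.

\begin{lem}\label{lem:equi}
Condition on the marked primes outside $I\cup\{i_0\}$. Up to an error $\exp(-\ell^9)$ in total variation, the matrix $(B_{ij})_{i,j\in I}$ over $A_h$ is distributed as follows.
\begin{enumerate}
\item The pairs $\gamma_i=(\beta_i,(B_{ij})_{j\in I\text{ small}})$, for large $i$, are independent. The second component of each is uniform.
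\item The entries $B_{ij}$ with $i<j$ large, and the bits $B_{ii}-\beta_i$ with $i$ large, are uniform, independent, and independent of the $\gamma_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The prime $P_i^{(0)}$ is uniform among the primes of degree $d_i/h$ over $\F_{q^h}$, apart from a proportion $O(Nq^{-d_i/2})$ which do not occur. So (1) follows from Lemma \ref{lem:symbols} and \eqref{eq:weil}.

For (2) it suffices to treat $[P_{i_0}/P_i]$ in place of $B_{ii}-\beta_i$, after adjoining to $\gamma_i$ the symbols of $P_i$ with the conditioned primes. Consider a nontrivial character of the variables in (2), multiplied by the indicator of given values of the $\gamma_i$. The character involves some pair of large primes $P_i,P_j$. Fix all the others. What remains has the form
\[
\Ex\,f_1(P_i)f_2(P_j)(-1)^{[R_j/P_i^{(0)}]},\qquad |f_1|,|f_2|\le1,
\]
where $R_j$ is a nonconstant monic divisor of $P_j$ over $\F_{q^h}$ determined by the marked prime $P_j$. Apply Cauchy--Schwarz to remove $f_1$, and use \eqref{eq:weil} for the character attached to $R_jR_j'$ when $P_j\ne P_j'$. The result is $O(\exp(-\ell^{10}/10))$. There are $2^{O(\ell^5)}$ characters and values, so Fourier inversion finishes the proof.
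\end{proof}

In the next two sections we compute with this distribution. We only add probabilities belonging to different $h$, so no independence between them is needed.

We divide the types into three classes. A type is
\begin{itemize}
\item \emph{ordinary} if $2^v\le\ell^{0.9}$, $h\le\ell^{0.99}$ and $f(e)\le\ell^{0.001}$;
\item \emph{deep} if $2^v>\ell^{0.9}$, or if $2^v>\ell^{0.1}$ and $h>\ell^{0.99}$;
\item \emph{sparse} otherwise.
\end{itemize}

\section{Maximal unlinked sets}

Fix an ordinary type. When $h=1$ we first remove a trivial factor. Let $\epsilon=(\epsilon_i)$, so that $\epsilon\cdot\mathbf 1=1$ because $N$ is odd. Each row of $B(1)\bmod 2$ sums to zero by Proposition \ref{prop:M}, and then so does each column by Lemma \ref{lem:symbols}. In $B+\lambda E$, replace column $i_0$ by the sum of all columns and row $i_0$ by the sum of all rows. Elimination then gives
\begin{equation}\label{eq:reduced}
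(\lambda)\oplus\big(B+\lambda(E+\epsilon\epsilon^{\top})\big)_{I\times I}.
\end{equation}
The same operations work near $\infty$, with $(1)$ in place of $(\lambda)$. For $h=1$ we now let $\PP$ denote the pencil on $I$ formed with $E+\epsilon\epsilon^\top$ in place of $E$. This changes $\sum\nu(\pi)$ by at most $1$. Since $I$ has an even number of odd indices, $E+\epsilon\epsilon^\top$ is invertible on them.

For any ordinary type, write $r=|I|$. List the small indices of $I$ first, then the large odd ones, and then the large even ones by increasing degree. Let $k_0$ be the total size of the first two groups. For $k_0\le k\le r$, let $\PP_k$ be the leading $k\times k$ block of $\PP$ and let $X_k(\pi)$ be its corank at $\pi$. By Lemma \ref{lem:anatomy} we have $r\le5\ell/h$, each of the last two groups has at least $\ell/(6h)$ members, and the last $s$ indices are very large.

For $\lambda\in\Fb_2$ let $H=\F_2(\zeta,\lambda)$. Put $\lambda_1=\lambda_2=\lambda+\kappa\omega$ if $h>1$, and $(\lambda_1,\lambda_2)=(\lambda,\lambda+\kappa)$ if $h=1$. We call $(\zeta,\lambda)$ \emph{self-dual} if $H$ has an automorphism $\iota$ of order $2$ with $\iota\zeta=\zeta^{-1}$ and $\iota\lambda_1=\lambda_2$. Given $H$ and $v$, this allows at most $|H|^{1/2}+1$ values of $\zeta$, and at most $|H|^{1/2}$ values of $\lambda$ for each.

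\begin{prop}\label{prop:moment}
Suppose $|H|=2^m$ with $m\le\ell^{0.002}$. For $k_0\le k\le r$,
\[
\Ex\,|H|^{X_k(\lambda)}\le\begin{cases}3+|H|^{1/2}&\text{if }(\zeta,\lambda)\text{ is self-dual},\\3&\text{otherwise}.\end{cases}
\]
\end{prop}

\begin{proof}
We have
\begin{equation}\label{eq:fourier}
|H|^{X_k(\lambda)}=|H|^{-k}\sum_{u,w\in H^k}(-1)^{\Tr(w^\top\PP_k(\lambda)u)},
\end{equation}
where $\Tr$ is the trace to $\F_2$. Put $z_i=(u_i,w_i)\in H^2$. The quadratic form $Q(u,w)=\Tr(uw)$ on $H^2$ has the nondegenerate polar form $\langle z,z'\rangle=\Tr(wu'+w'u)$. It is preserved by $Z(u,w)=(\zeta u,\zeta^{-1}w)$.

An entry $B_{ij}=b$, together with its transposed entry, contributes $\langle z_i,b(Z)z_j\rangle$ to the exponent, apart from a term independent of $b$. Call $z,z'$ \emph{unlinked} if $\langle z,b(Z)z'\rangle=0$ for all $b$. Averaging over the variables in Lemma \ref{lem:equi}(2) removes every tuple except those whose large coordinates are pairwise unlinked zeros of $Q$.

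For such a tuple, all but at most $2m$ of the large coordinates lie in the $\F_2$-span of the other large coordinates. Let $\UU$ be the $\F_2[Z]$-module generated by these dependent coordinates. Each of them is unlinked with itself. So $Q$ vanishes on $\UU$, and every large coordinate lies in $\UU^\perp$. In particular $|\UU|\le|H|$.

The tuples with $|\UU|<|H|$ number at most
\[
2^{4m^2}(k+1)^{2m}|H|^{4m+2s}(|H|/2)^k.
\]
Since $k\ge\ell^{0.01}/6$, they contribute $O(2^{-k/2})$ to \eqref{eq:fourier}, even if each is counted $2^{4m^2}$ times. We may therefore add or remove them freely.

If $|\UU|=|H|$ then $\UU^\perp=\UU$, so all large coordinates lie in $\UU$. By \eqref{eq:spin}, the element $\beta_i$ then contributes only $\kappa\epsilon_i\Tr(\omega u_iw_i)$. Averaging over the second components of the $\gamma_i$ now forces the small coordinates into $\UU$ as well. Hence
\[
\Ex\,|H|^{X_k(\lambda)}=\sum_{\UU}\Ex_{z\in\UU^k}(-1)^{\Phi(z)}+o(1),
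\]
where $\UU$ runs over the $Z$-stable subspaces of size $|H|$ on which $Q$ vanishes. Up to a quadratic form in the small coordinates,
\[
\Phi(z)=\begin{cases}\sum_{i\text{ odd}}\Tr(\lambda_1u_iw_i)&\text{if }h>1,\\ \sum_{i<j\text{ odd}}\langle z_i,\Lambda z_j\rangle&\text{if }h=1,\end{cases}
\qquad \Lambda(u,w)=(\lambda_1u,\lambda_2w).
\]

Suppose $\UU$ is not $\Lambda$-stable, so that $\langle z,\Lambda z'\rangle$ is not identically zero on $\UU$. Let $k_1$ be the number of large odd indices. We claim that the polar form of $\Phi$ has rank at least $k_1-1$. For $h>1$ this is clear, as each summand has polar form $\langle z,\Lambda z'\rangle$. For $h=1$, a vector in the radical satisfies $\langle\xi,\Lambda z_{i+1}\rangle=\langle z_i,\Lambda\xi\rangle$ for all $\xi\in\UU$ and all consecutive large odd indices $i,i+1$. Each pair imposes a new condition on $z_{i+1}$, which proves the claim. All such $\UU$ together therefore contribute $O(2^{4m^2-k_1/2})=o(1)$.

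It remains to count the $\UU$ stable under both $Z$ and $\Lambda$. The two factors of $H^2$ are simple $\F_2[Z,\Lambda]$-modules. So $\UU$ is one of them, or it is a graph $\{(u,c\,\iota u)\}$ with $c\ne0$, where $\iota$ is an automorphism with $\iota\zeta=\zeta^{-1}$ and $\iota\lambda_1=\lambda_2$. In the second case $\iota^2=1$. The condition $\Tr(cu\,\iota u)=0$ for all $u$ forces $\iota\ne1$ and $\iota c=c$. This leaves fewer than $|H|^{1/2}$ graphs, and none unless the pair is self-dual.
\end{proof}

\section{Bounding the degree of a multiple root}

\subsection{Ordinary types}

\begin{prop}\label{prop:ordinary}
Almost always the following hold.
\begin{enumerate}
\item For every ordinary type and every $\pi\in\mathbb P^1(\Fb_2)$, there is $k\ge r-s$ with $X_k(\pi)=0$.
\item The sum of $\nu(\pi)$ over all ordinary types and all $\pi$ is at most $\ell^{0.01}$.
\item For $h=1$, every finite $\lambda$ with $X_r(\lambda)\ge2$ satisfies $|H|^{X_r(\lambda)}\le\ell^{0.001}$.
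\end{enumerate}
\end{prop}

\begin{proof}
Fix a type and put $F=\F_2(\zeta)$. Apply Proposition \ref{prop:moment} to one $\lambda$ of degree $s$ over $F$. It shows that, outside negligible probability, no $\det\PP_k$ vanishes identically. Then for each $k$ at most $r$ points have $X_k>0$.

We may also assume that $X_{k_0}\le r/\log\ell$ everywhere. For points of degree greater than $\log\ell$ over $F$, this follows from the degree of the determinant. For the other finite points it follows from Proposition \ref{prop:moment} and Markov's inequality. At $\infty$ we have $X_{k_0}\le s$.

In passing from $\PP_k$ to $\PP_{k+1}$ we add an even index. Given $\PP_k$, the new row and column of $B$ are $b(\zeta)$ and $b(\zeta^{-1})$ for a uniform $b\in A_h^k$. Fix $\pi$ and let $X=X_k(\pi)$. The new row lies in the old row space for $b$ in a subgroup of index at least $|F|^X$, and similarly for the column. At $\infty$ we apply this to the even block. If neither event occurs, the corank falls by one. It can rise, by one, only if both occur.

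So for $X\ge2$ the corank falls with probability at least $1/2$ and rises with probability at most $1/4$. For $X=1$ the corresponding bounds are $1/4$ and $1/2$. Put $V(0)=0$ and $V(X)=(5/4)^X$ for $X\ge1$. As long as the corank is positive, each step multiplies the expectation of $V$ by at most $0.97$.

Starting from $X$, the corank thus stays positive for $j$ steps with probability at most $(5/4)^X0.97^j$. This is negligible for $X\le r/\log\ell$ and $j=r-k_0$, and also for $X=1$ and $j=s$. Summing over the starting times, and over the at most $r$ points at each, proves (1).

Let $\nu_k$ be the function $\nu$ for $\PP_k$. The rows of $\PP_k$ define an injective map to $\OO_{\mathbb P^1}^k$ from a sum of copies of $\OO_{\mathbb P^1}$ and $\OO_{\mathbb P^1}(-1)$. Its cokernel $\mathcal N$ is a torsion sheaf on $\mathbb P^1_F$. The source has no $H^1$, so $F^k\to H^0(\mathcal N)$ is onto. Hence the new row is uniform in each stalk $\mathcal N_\pi$.

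Now $\nu_k(\pi)$ is the length of $\mathcal N_\pi$ minus the length of a largest cyclic summand. Also $\nu_{k+1}(\pi)$ is at most the length of $\mathcal N_\pi$ modulo the new row. Let $\xi$ be the length of that cyclic summand modulo the projection of the new row. Then
\[
\nu_{k+1}(\pi)\le\nu_k(\pi)+\xi,\qquad\Prob(\xi\ge j)\le|H|^{-j},
\]
where $H$ is the residue field of $\pi$. Outside negligible probability we have $|H|^\xi\le2^s$ for all $k$ and $\pi$. Together with (1), this shows that $\nu(\pi)\le s^2$ everywhere, and that $\nu(\pi)=0$ if $|H|>2^s$.

Fix $v$ and a field $H$ with $|H|\le2^s$. By Proposition \ref{prop:moment}, the expected number of pairs $(\zeta,\lambda)$ generating $H$ with $X_r(\lambda)\ge2$ is
\[
\ll|H|^{-2}\left(|H|^2+|H|\cdot|H|^{1/2}\right)\ll1 .
\]
If (1) holds and $X_r(\infty)\ge2$, then the corank at $\infty$ rose from a positive value in one of the last $s$ steps. This has probability at most $s/|F|$, and at most $|F|$ values of $\zeta$ generate $F$. Summing over $v$ and $H$ and applying Markov's inequality proves (2).

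For $h=1$, Proposition \ref{prop:moment} bounds the probability that (3) fails with $|H|\le2^s$ by
\[
\sum_H\frac{4|H|}{\max(|H|^2,\ell^{0.001})}\ll\ell^{-0.0005}.\qedhere
\]
\end{proof}

For $h=1$ we need one more property. Let $U_\lambda$ and $U_\lambda^*$ be the subspaces of the right and left kernels of the $n\times n$ matrix $B(1)+\lambda E$ over $\Fb_2$ defined by $\epsilon\cdot u=0$. The map $u\mapsto(u_i-u_{i_0})_{i\in I}$ embeds them in the kernels of the second summand of \eqref{eq:reduced}. So both have dimension at most $X_r(\lambda)$.

\begin{lem}\label{lem:zeros}
Almost always, for every $\lambda$ with $\dim U_\lambda^*\ge2$, there are $K$ very large indices at which all vectors of $U_\lambda$ and $U^*_\lambda$ vanish.
\end{lem}

\begin{proof}
Place bases of $U_\lambda$ and $U_\lambda^*$, defined over $H$, side by side. This gives a tuple $w=(w_i)$ with $w_i\in H^j$. By Proposition \ref{prop:ordinary}(3) we may assume $|H|^j\le\ell^{0.002}$. Let $W$ be the $\F_2$-span of the differences $w_i-w_{i'}$. Since $\sum\epsilon_iw_i=0$ and $\sum\epsilon_i=1$, every $w_i$ lies in $W$. There are $\exp(O(\log^2\ell))$ choices for $\lambda$, the two dimensions and $W$. Fix them.

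Given $w$, the kernel equations and reciprocity prescribe $\sum_{i'\ne i}B_{ii'}(w_{i'}-w_i)$ for each $i$. Choose a set $J$ of $\dim W+1$ indices whose coordinates affinely span $W$. For large $i\notin J$, the entries $B_{ii'}$ with $i'\in J$ make these sums independent and uniform in $W$. So $w$ satisfies the equations with probability at most $|W|^{-n+s+|J|}$.

A uniform element of $W^n$ has on average at least $\ell^{0.998}/5$ zeros at very large indices. It has fewer than $K$ with probability $O(\exp(-\ell^{0.99}))$. The expected number of offending $w$ is therefore negligible.
\end{proof}

\subsection{Deep types}

\begin{prop}\label{prop:deep}
Almost always there is no multiple root of deep type.
\end{prop}

\begin{proof}
Fix a deep type with $r=|I_h|\ge2$. By Lemma \ref{lem:anatomy}, all indices of $I_h$ are large and $r^4s=o(2^v)$. We can order $I_h$ so that the first $r-1$ indices are either all even, or consist of an even number of even indices followed by at least one odd index.

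For a matrix $C$ on $I_h$, delete the last row of its pencil. Let $g_1$ and $g_2$ be the minors omitting the last and the first column. They are binary forms of the same degree in $(\mu,\lambda)$. Let $R(C)$ be their resultant if this degree is positive, and $g_2$ otherwise. Then $R$ is homogeneous of degree at most $2r^2$ in the entries of $C$. By Lemma \ref{lem:normalize}, a multiple root $a$ of this type satisfies $R(B(a))\in\fa$.

Let $C$ be the adjacency matrix over $\F_2$ of the path $1,2,\dots,r$. Then $g_2$ is a power of $\mu$. In the case of positive degree, $g_1(0,1)$ is the determinant for a path with an even number of vertices, which is $1$. So $R(C)\ne0$. It follows that for any $C_0$, the polynomial $R(C_0+C)$ in the entries of a symmetric matrix $C$ with zero diagonal has nonzero top degree part, and this part has coefficients in $\F_2$.

Map $A_h$ to $\Fb_2[[y]]/(y^{2^v})$ by $x\mapsto\zeta(1+y)$. The element $x^e+x^{-e}$ has order $2$ in $y$. Let $\mathcal Z$ be the $\F_2$-span of its powers of exponent less than $s$. It has $2^s$ elements, whose differences have order less than $2s$. The distribution of $B$ is unchanged if we add an independent uniform element of $\mathcal Z$ to each pair $B_{ij},B_{ji}$.

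Lift to $\Fb_2[[y]]$ and substitute these elements into $R$ one at a time. A primitive linear polynomial has order at least $2s$ at no more than one element of $\mathcal Z$. Factoring over an algebraic closure, we see that each substitution raises the least order of a coefficient by at most $4r^2s$, except with probability $2r^22^{-s}$. Outside negligible probability, $R(B)$ therefore has order at most $4r^4s<2^v/4$.

For $a$ of the given type we have $\ord(a/\zeta-1)\le\frac43\cdot2^{-v}$. Substituting $y=a/\zeta-1$ in $\OO/\fa$ now gives $R(B(a))\notin\fa$.
\end{proof}

\subsection{Sparse types}

\begin{prop}\label{prop:sparse}
Almost always there are at most $\ell^{0.3}$ distinct multiple roots of sparse type, and for each of them every index in $I_h$ is very large.
\end{prop}

\begin{proof}
For a sparse type we have $e>\ell^{0.001}$. So $I_h$ has at most one small index, which we list first. Put $r=|I_h|$ and $F_0=\F_2(\zeta+\zeta^{-1})$. We claim that
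\begin{equation}\label{eq:sparse}
\Prob(\PP\text{ has corank at least }2\text{ at some point})\ll r^2/|F_0|.
\end{equation}
Suppose the leading $k\times k$ block has corank at most $1$ everywhere, as it does for $k=1$. The next row and column of $B$ have the distribution of
\[
b=z+\zeta z',\qquad b^*=z+\zeta^{-1}z',
\]
with $z,z'$ uniform in $F_0^k$. At a given point of corank $1$, the corank rises with probability at most $1/|F_0|$. This deals with $\infty$. It also deals with all points if the determinant of the block is not identically zero.

Otherwise there are polynomial vectors $w(\lambda)$ and $w^*(\lambda)$ of degree at most $k$ which span the right and left kernels at every finite point. The corank can rise only at a common zero of $b\cdot w(\lambda)$ and $b^*\cdot w^*(\lambda)$. Since $w$ and $w^*$ vanish nowhere, the resultant of these two polynomials is a nonzero polynomial in $(b,b^*)$, of degree at most $2k$. If both vectors are constant we use $b\cdot w$ instead. As $\zeta\ne\zeta^{-1}$, this is also a nonzero polynomial in $(z,z')$. It vanishes with probability at most $2k/|F_0|$. Summing over $k$ proves \eqref{eq:sparse}.

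If $e$ is not special then $|F_0|>\ell^{30}$, so almost always none of these types has a multiple root. If $e$ is special then $h>\ell^{0.99}$, $e>\ell^{0.89}$ and $r\le5\ell^{0.01}$. At most $2|F_0|$ values of $\zeta$ give the same field $F_0$. By \eqref{eq:sparse}, almost always at most $\ell^{0.03}$ of these types have a multiple root.

Finally $\det M(x)\equiv\prod(x^{d_i}-1)\bmod2$. So the number of distinct roots congruent to $\zeta$ is at most the sum, over $i\in I_e$, of the largest power of $2$ dividing $d_i$. By Lemma \ref{lem:anatomy}(1) and (5), this is at most $5\ell^{0.11}\cdot\ell^{0.12}$. The last assertion also follows from Lemma \ref{lem:anatomy}(5).
\end{proof}

\section{Computing the higher digits}

Fix $a\in\OO$ of degree at most $\ell$ over $\Q_2$, and let $\fb$ be $\fa$ or $\fm$. Let $A$ be the image of $\Z_2[a]$ in $\OO/\fb$. Fix distinct very large indices $p,j,i_1,\dots,i_K$. Let $\EE$ be the event that there are $u,u^*\in\OO^n$ with $M(a)u=0$ and $u^*M(a)=0$ such that
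\begin{equation}\label{eq:pattern}
u_j,\,u_p^*\in\OO^\times,\qquad u_j^*=0,\qquad u_{i_k},\,u^*_{i_k}\in\fb\quad(1\le k\le K).
\end{equation}
In this section we use the actual distribution of the marked primes.

\begin{prop}\label{prop:digits}
For every event $\mathcal G$ determined by the Legendre symbols $[P_{i'}/P_i]$,
\[
\Prob(\EE\cap\mathcal G)\le|A|^{-K}\Prob(\mathcal G)+\exp(-\exp(\ell^{0.96})).
\]
\end{prop}

For $1\le k\le K$ put $T_k=\{i_1,\dots,i_k\}$ and $S_k=T_k\cup\{p,j\}$. Let $\Psi_k\in A$ be the image of $b_{pj}^{T_k}(a)$.

\begin{lem}\label{lem:box}
Let $\psi:A\to\F_2$ be a nonzero linear map. For each $i\in S_k$, let $f_i$ be a function of the marked primes which is bounded by $1$ and does not depend on the $i$th. Then
\[
\Big|\Ex\,(-1)^{\psi(\Psi_k)}\prod_{i\in S_k}f_i\Big|\le\exp(-\exp(\ell^{0.965})).
\]
\end{lem}

\begin{proof}
Apply Cauchy--Schwarz once for each $i\in T_k\cup\{j\}$, replacing $P_i$ by two independent copies $P_i',P_i''$ and removing $f_i$. The $2^{k+1}$th power of the left side is then at most
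\[
\Ex_{(P_i',P_i'')}\big|\Ex_{P_p}(-1)^{\Sigma}\big|,
\]
where $\Sigma$ is the sum of $\psi(\Psi_k)$ over the $2^{k+1}$ ways of choosing one copy of each prime. The two copies of $P_i$ are the same polynomial with probability $O(Nq^{-d_i})$. So we may suppose that the copies form a set $S$ of $2k+2$ distinct primes.

Let $V=\F_2^k$, and map $\overline G_S$ to $V$ by its action on the roots $\sqrt{P_i'P_i''}$ for $i\in T_k$. Denote this map, and the induced map to $\F_2[V]$, by a bar. Since Fox derivatives are cocycles,
\[
\gamma\longmapsto\Big(\sum_{P\in\{P_j',P_j''\}}\ \sum_{0\le m<d_j}\psi(a^m)\,\overline{\partial\gamma/\partial\tau_{P,m}},\ \overline\gamma\Big)
\]
is a homomorphism $\overline G_S\to\F_2[V]\rtimes V$. Modulo $2$, the sum of $\eta_{T_k}$ over the choices of copies is the indicator function of $(1,\dots,1)\in V$. So $\Sigma$ is the coefficient of $(1,\dots,1)$ in the first component of the image of $y_p$.

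Let $\varrho$ be the resulting signed permutation representation of $\overline G_S$ on $\mathbb C^V$. Then $(-1)^\Sigma=\langle\varrho(y_p)\xi,\xi'\rangle$ for fixed vectors with $\|\xi\|\,\|\xi'\|=2^{k/2}$.

Choose $m<d_j$ with $\psi(a^m)=1$. Starting from $\tau_{P_j',m}$, take successive commutators with the $\tau_{P_i'}$ for $i\in T_k$. The result maps to the norm element of $\F_2[V]$, which acts as $-1$. Hence $\varrho$ has no invariants.

Let $\Gamma$ be a finite characteristic quotient of $\overline G_S$ through which $\varrho$ factors. Let $\widetilde\Gamma$ be a finite quotient of $G$ of the form $\Gamma\rtimes\langle\varphi\rangle$, and let $\widetilde\varrho$ be the representation of $\widetilde\Gamma$ induced from $\varrho$. It has no $\Gamma$-invariants, and
\[
(-1)^\Sigma=\langle\widetilde\varrho(\sigma_{P_p})\,\widetilde\varrho(\varphi^{-d_p})\xi,\ \xi'\rangle .
\]
Averaging over the marking of $P_p$ averages $\sigma_{P_p}$ over its conjugacy class. By Schur's lemma the result is $\sum_\theta c_\theta\,\theta(\sigma_{P_p})/\theta(1)$. Here $\theta$ runs over the irreducible constituents of $\widetilde\varrho$, and $\sum|c_\theta|\le2^{k/2}$. By \eqref{eq:weil} the average over $P_p$ is $O(2^{k/2}Nq^{-d_p/2})$. All degrees involved are at least $\exp(\ell^{0.97})$, while $k\le\ell^{0.95}$, so the lemma follows.
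\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:digits}]
For $0\le k\le K$, let $\mathbf A_k$ be the list of all the bits $\eta_{i'}(y_i)$ and all the residues
\[
b_{ii'}^T(a)\bmod 2^{k+1-|T|}\Z_2[a],\qquad|T|\le k .
\]
By \eqref{eq:B} it determines $B(a)$ modulo $2^{k+1}$. It takes at most $\exp(\exp(\ell^{0.96}))$ values. Let $\EE_k$ be the event that $\mathbf A_k$ has a value which it attains somewhere on $\EE\cap\mathcal G$. Then
\[
\EE\cap\mathcal G\subset\EE_K\subset\dots\subset\EE_0\subset\mathcal G .
\]

Let $k\ge1$. Form $\mathbf A_k^-$ from $\mathbf A_k$ by removing the residues with $T\cup\{i,i'\}=S_k$. Since $|S_k|=k+2$, these have $|T|=k$ and $i\ne i'$. The list $\mathbf A_k^-$ still determines $\mathbf A_{k-1}$. Each of its entries is independent of at least one marked prime with index in $S_k$.

Take two outcomes in $\EE$ with the same $\mathbf A_k^-$, and let $B,B'$ be their matrices. Let $u^*$ be the left vector for the first and $u$ the right vector for the second. Then $u^*(B'(a)-B(a))u=0$. Divide this equation by $2^k$ and reduce modulo $\fb$. Only the removed residues can contribute. By \eqref{eq:pattern} their coefficients $u_i^*u_{i'}$ lie in $\fb$, except for $(i,i')=(p,j)$, where the coefficient is a unit. So the two outcomes have the same $\Psi_k$.

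It follows that on $\EE_k$ the value of $\Psi_k$ is a function of $\mathbf A_k^-$. On the other hand, the indicator of $\mathbf A_k^-=\alpha$ is a product of the kind allowed in Lemma \ref{lem:box}. So for any $\alpha$ and any $c\in A$,
\[
\Prob(\mathbf A_k^-=\alpha,\ \Psi_k=c)\le|A|^{-1}\Prob(\mathbf A_k^-=\alpha)+\exp(-\exp(\ell^{0.965})).
\]
Summing over the values $\alpha$ attained on $\EE_k$ gives
\[
\Prob(\EE_k)\le|A|^{-1}\Prob(\EE_{k-1})+\exp(-2\exp(\ell^{0.96})).
\]
The proposition follows by induction on $k$.
\end{proof}

\section{Main results and implications}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may discard the outcomes for which Propositions \ref{prop:ordinary}, \ref{prop:deep}, \ref{prop:sparse} or Lemma \ref{lem:zeros} fail. Suppose $F_D$ has a multiple root, and choose one, $a$, whose type $(\zeta,v)$ has $v$ maximal. The type is not deep, so $2^v\le\ell^{0.9}$. All conjugates of $a$ over $\Q$ are multiple roots. By Lemma \ref{lem:count} and Propositions \ref{prop:ordinary}(2) and \ref{prop:sparse},
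\[
[\Q(a):\Q]\ll m_v:=\ell^{0.3}+2^v\ell^{0.01}.
\]
The minimal polynomial of $a$ has integer coefficients and roots of absolute value $\sqrt q$. So $a$ belongs to a set of $\exp(O(m_v^2))$ numbers which does not depend on $D$.

We now arrange \eqref{eq:pattern}. Both kernels of $M(a)$ have dimension at least $2$. Choose a primitive $u$ in the right kernel with $\sum d_iu_i=0$. If $h=1$, every integral $u^*$ in the left kernel satisfies $\epsilon\cdot u^*\equiv0\bmod\fm$. Indeed, by Proposition \ref{prop:M},
\[
0=u^*\,\frac{M(a)-M(1)}{a-1}\,\mathbf 1\equiv\sum_id_iu_i^*\pmod\fm .
\]

We claim that $u$, and every primitive $u^*$ in the left kernel, has a unit coordinate at a very large index. By Lemma \ref{lem:normalize} their reductions are supported on $I_h$, which settles the sparse case. In the ordinary case, suppose that one of these reductions vanishes at all very large indices. Let $\pi$ be the reduction of $\lambda_a$, and take $k\ge r-s$ with $X_k(\pi)=0$. The vector is supported on the first $k$ indices of $I$. If $\pi$ is finite, it lies in a kernel of $\PP_k(\pi)$. For $h=1$ this uses its orthogonality to $\epsilon$. If $\pi=\infty$, it is supported on the even indices and lies in a kernel of the even block of $\PP_k$. In both cases it is zero, which is a contradiction.

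So we may choose a very large $j$ with $u_j$ a unit, then a primitive $u^*$ with $u_j^*=0$, and then a very large $p$ with $u_p^*$ a unit. We take $i_1,\dots,i_K$ to be the first $K$ very large indices of the following kind.
\begin{itemize}
\item If $h>1$, we use indices outside $I_h$ and take $\fb=\fa$.
\item If $h=1$ and $\lambda_a\notin\OO$, we use odd indices and take $\fb=\fm$.
\item If $h=1$ and $\lambda_a$ reduces to a finite point $\lambda$, then $\dim U^*_\lambda\ge2$. We use the common zeros from Lemma \ref{lem:zeros} and take $\fb=\fm$.
\end{itemize}
In every case \eqref{eq:pattern} holds, and the indices $p,j,i_1,\dots,i_K$ are distinct. The tuple $(i_1,\dots,i_K)$ is determined by $a$, the degrees and the Legendre symbols. Also $|A|\ge2^{2^v/4}$. This is trivial for $v=0$. For $v\ge1$ it holds because the elements $(a^e-1)^m$ with $0\le m<2^v/4$ have distinct valuations less than $1/3$.

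Apply Proposition \ref{prop:digits}, with $\mathcal G$ the event that a given tuple $(i_1,\dots,i_K)$ is selected. For fixed $a$ these events are disjoint. Summing over the tuples and over $p$, $j$, $a$ and $v$, the remaining probability of a multiple root is at most
\[
\sum_{2^v\le\ell^{0.9}}\exp(O(m_v^2))\,n^2\left(2^{-2^vK/4}+n^K\exp(-\exp(\ell^{0.96}))\right).
\]
Since $m_v^2\ll2^v\ell^{0.92}=o(2^vK)$, this is negligible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \cite[Theorem 2]{Tate}, the ring $\mathrm{End}_{\F_q}(J_D)$ is commutative exactly when $F_D$ is squarefree. The functional equation has sign $+1$, so a zero at $s=1/2$ has even order. Both statements now follow from Theorem \ref{thm:main}.
\end{proof}

\section{Future work and conjectures}

We used that $N$ is odd in Proposition \ref{prop:M} and in the treatment of $h=1$. For even $N$ there is a second trivial eigenvalue, and we have not treated this case. We expect Theorem \ref{thm:main} to hold there as well, and also for characters of any fixed odd prime order dividing $q-1$.

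It is natural to conjecture the stronger statement that $F_D$ is almost always irreducible when $q$ is fixed. Our argument does not reach this. It detects a repeated factor through a kernel of dimension two, and a factorization into distinct factors produces no such kernel.

\end{document}
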